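\documentclass[a4paper,reqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[margin=1.3in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[equation]{Definition}
\setlist[enumerate]{label=\normalfont(\alph*),itemsep=0em}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\A}{\mathbf A}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\Gm}{\mathbf G_m}
\newcommand{\OO}{\mathcal O}
\newcommand{\id}{\mathrm{id}}

\title{Coordinates of polynomial rings over the rational numbers\\ cannot be recognised by an algorithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

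\begin{abstract}\noindent
A polynomial in $n$ variables is called a coordinate if it is a component of a polynomial automorphism. For $n=2$, several algorithms recognise coordinates. We prove that for $n\geq 30$ there is no such algorithm over $\Q$, nor over any other formally real field. Our polynomials are built from group presentations: they are coordinates if the group is trivial, and otherwise their real zero locus is not simply connected. The same examples show that linearisability of torus actions on affine space over $\Q$ is undecidable.
\end{abstract}

\section{Introduction}
A polynomial $f\in k[x_1,\ldots,x_n]$ is a \emph{coordinate} if there exist $f_2,\ldots,f_n$ with $k[f,f_2,\ldots,f_n]=k[x_1,\ldots,x_n]$. Deciding whether a given polynomial is a coordinate is a basic problem of affine algebraic geometry. Algorithms in two variables can be found in \cite{vdE}, \cite{SY97}, \cite{DY}, \cite{BE}, and in three variables a theorem of Kaliman \cite{Kal} reduces the problem over $\mathbf C$ to the recognition of affine planes. To our knowledge, the existence of an algorithm was open for every $n\geq 4$. In this paper, we show that over $\Q$ there is none once $n$ is large:

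\begin{thm}\label{thm main}
Let $n\geq 30$, and let $k$ be a formally real field, such as $\Q$ or $\R$. There is no algorithm that, given $f\in\Q[x_1,\ldots,x_n]$, decides whether $f$ is a coordinate of $k[x_1,\ldots,x_n]$.
\end{thm}

This follows from the more precise Theorem~\ref{Thm reduction}, which also rules out an algorithm for stable coordinates. As a consequence, the degrees of $f_2,\ldots,f_n$ admit no computable bound in terms of $f$ (Corollary~\ref{Cor degree}), in contrast with the bound of \cite{BCW} for the inverse of an automorphism. We also deduce that linearisability of $\Gm$-actions and of involutions on $\A^{30}_\Q$ is undecidable (Corollary~\ref{Cor linearisation}).

Our obstruction is the fundamental group of a real locus. The proof therefore says nothing about algebraically closed fields, and we do not settle the problem there.

\subsection*{Relation to earlier work}
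The closest undecidability results that we know are those of Kanel-Belov and Chilikov \cite{KBC} on embeddings of affine varieties and of Poonen \cite{Poo} on automorphisms moving a point into a subvariety. Both rest on Hilbert's tenth problem. Our model is instead Novikov's theorem that spheres of dimension at least $5$ cannot be recognised \cite{VKF}, from which we take the group theory. In topology, the $h$-cobordism theorem then shows that a trivial group gives the standard object. Most of this paper supplies a substitute for that step.

We use affine modifications \cite{KZ} as handle attachments, a point of view explained in \cite{ADWW}. Detecting a failure of polynomial rigidity on real points, and straightening the centre of a modification by means of its graph, both go back to Asanuma \cite{Asa}.

\subsection*{Outline of the paper}
In \S\ref{Sec homotopies}, we show that on a class of flexible affine varieties, homotopic maps differ by a family of automorphisms. In \S\ref{Sec complex}, we construct members of this class that have the $\A^1$-homotopy type of $K\wedge\Gm^{\wedge3}$, for $K$ the $2$-complex of a group presentation.

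The reduction is carried out in \S\ref{Sec reduction}. For a suitable presentation, the variety attached to $K$ has a computable endomorphism that kills the fundamental group of its real points. This endomorphism is homotopic to the identity if the group is trivial, and is always so after one suspension. We modify an affine space along the graph of the suspended map. The result is always an affine space, and it carries a function that is a coordinate exactly when the group is trivial.

\section{Some lemmas on homotopies and automorphisms}\label{Sec homotopies}
All rings and schemes are over $\Q$, and varieties are geometrically integral. We write $\mathscr H$ for the unpointed $\A^1$-homotopy category \cite{MV}, call two morphisms \emph{homotopic} if they agree in $\mathscr H$, and write $X/Y$ for the homotopy cofibre of a map $Y\to X$. We abbreviate `locally nilpotent derivation' to LND.

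Let $D$ be a smooth affine variety. A \emph{family} on $D$ is an automorphism $\Gamma$ of $D\times\A^m$ over $\A^m$ with $\Gamma(0)=\id$. For a ring $R$, the automorphisms $\Gamma(\alpha)$ of $D_R$, where $\Gamma$ is a family and $\alpha\in R^m$, form a group $E(R)$ acting on $D(R)$. For example, an LND $\delta$ of $\OO(D)[\gamma]$ killing the parameters $\gamma$ gives the family $\exp(\tau\delta)$ in the parameters $(\tau,\gamma)$. As in \cite{AFKKZ}, we call $D$ \emph{flexible} if LNDs span its tangent bundle. We call $D$ \emph{polynomially homogeneous} if $D(\Q)\neq\varnothing$ and $E(k[T])$ is transitive on $D(k[T])$ for every field $k\supseteq\Q$ and every finite set of variables $T$.

The first lemma is Quillen's patching argument \cite{Qui}.

\begin{Lemma}\label{Lem patching}
Let $D$ be a smooth affine variety.
\begin{enumerate}
\item If $A\to B$ is a ring map and $f\in A$ is such that $A\to B/f$ is surjective, then $E(B_f)=E(B)\cdot E(A_f)$.
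\item Let $R$ be a domain and $x\in D(R[s])$. If $x\in E(R_{\mathfrak m}[s])\cdot x(0)$ for every maximal ideal $\mathfrak m\subseteq R$, then $x\in E(R[s])\cdot x(0)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\Gamma$ be a family, let $r\geq0$, and regard $\alpha$, $\alpha'$, $f$ as indeterminates. The automorphism
\[
\Gamma\big((\alpha+f^N\alpha')/f^r\big)\circ\Gamma(\alpha/f^r)^{-1}
\]
and its inverse are the identity for $\alpha'=0$. For $N\gg0$ they thus have no pole along $f=0$, and we get a family in the parameters $(\alpha,\alpha',f)$. This proves (a), since $B=A+f^NB$.

In (b), the elements $f$ for which $x=\Gamma(\alpha(s)/f^r)x(0)$ over $R_f[s]$, for some $\Gamma$, $r$ and $\alpha\in R[s]^m$, generate the unit ideal. For each of them, the family above shows that $x(s+f^Ns')\in E(R[s,s'])\cdot x(s)$ when $N\gg0$. Write $1=\sum_i f_i^Nc_i$, and substitute $(\sum_{j<i}f_j^Nc_js,\ c_is)$ for $(s,s')$ in the $i$-th of these relations.
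\end{proof}

The next result follows the pattern of Vorst's theorem for $\mathrm{GL}_n$ \cite{Vor} and of the representability theorems in \cite{AHW}.

\begin{Prop}\label{Prop representability}
Let $D$ be polynomially homogeneous, and let $R$ be a smooth $\Q$-algebra. Then the map $D(R)/E(R)\to\operatorname{Hom}_{\mathscr H}(\Spec R,D)$ is a bijection.
\end{Prop}

\begin{proof}
Fix $x_0\in D(\Q)$, and consider the functor $\Phi(A)=D(A)/E(A)$, pointed by $x_0$. By \cite[Thm.~1.1]{CTO}, the map $\Phi(A[s])\to\Phi(k(s))$ has trivial kernel whenever $A$ is a local ring of a smooth $\Q$-scheme with fraction field $k$, provided that the following hold:
\begin{itemize}[itemsep=0em]
\item $\Phi$ commutes with filtered colimits;
\item $\Phi(k[T])\to\Phi(k(T))$ has trivial kernel for all fields $k\supseteq\Q$;
\item if $A\subseteq B$ is a flat extension of finite type of Noetherian domains, and $0\neq f\in A$ satisfies $A/f\cong B/f$, then $\ker(\Phi(A)\to\Phi(A_f))$ surjects onto $\ker(\Phi(B)\to\Phi(B_f))$.
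\end{itemize}
The first is clear, and the second holds by assumption. For the third, let $x\in D(B)$ satisfy $x=\gamma x_0$ with $\gamma\in E(B_f)$, and write $\gamma=\gamma_1\gamma_2$ by Lemma~\ref{Lem patching}(a). Then $\gamma_1^{-1}x=\gamma_2x_0$ lies in $D(B)\times_{D(B_f)}D(A_f)=D(A)$, as required. Since $\Phi(k(s))$ is a point, so is $\Phi(A[s])$. By Lemma~\ref{Lem patching}(b), applied to each component of $\Spec R$, every $x\in D(R[s])$ lies in the orbit of $x(0)$.

Now set $S(R)=D(R[\Delta^\bullet])$. Let $P(R)$ be the simplicial group of elements $\gamma\in E(R[\Delta^\bullet][\tau])$ with $\gamma|_{\tau=0}=\id$. It is contractible by rescaling $\tau$. It acts on $S(R)$ through $\gamma\mapsto\gamma|_{\tau=1}$, which maps onto $E(R[\Delta^\bullet])$. By the previous paragraph, $\pi_0S(R)=D(R)/E(R)$, and each component of $S(R)$ is a homogeneous space under $P(R)$. Equivariant maps onto a homogeneous space under a simplicial group are fibrations, so
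\[
P(R)\times S(R)\to S(R)\times S(R),\qquad(\gamma,x)\mapsto(\gamma x,x)
\]
is a path fibration.

By \cite[Prop.~2.1.3 and Rmk.~2.1.2]{AHW}, we have $\pi_0S(R)=\operatorname{Hom}_{\mathscr H}(\Spec R,D)$ as soon as $S$ satisfies affine Nisnevich excision. This means that for every \'etale map $A\to B$ of smooth algebras and every $f\in A$ with $A/f\cong B/f$, the map from $S(A)$ to the homotopy fibre product of $S(B)\to S(B_f)\leftarrow S(A_f)$ is a weak equivalence. That homotopy fibre product is
\[
Q=\{(x,x',\gamma)\in S(B)\times S(A_f)\times P(B_f)\mid x=\gamma x'\}.
\]
The projection $Q\to P(B_f)$ is equivariant under $P(B)\times P(A_f)$. This group is transitive on $P(B_f)$: factor $\gamma$ by Lemma~\ref{Lem patching}(a), and normalise both factors at $\tau=0$. Thus $Q\to P(B_f)$ is a fibration with contractible base, and its fibre over the identity is $S(A)$.
\end{proof}

To produce polynomially homogeneous varieties, we consider subschemes $F\subseteq\A^n\times\A^{2r}$ given by equations
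\begin{equation}\label{Eq linear}
m_iy_i+m_i'y_i'=\ell_i\qquad(1\leq i\leq r),
\end{equation}
where $m_i,m_i',\ell_i$ are polynomials in the coordinates $\beta$ of $\A^n$. Put $I=\bigcap_i(m_i,m_i')$ and $\Sigma=V(I)\subseteq\A^n$, and let $F^\circ\subseteq F$ be the preimage of $\A^n\setminus\Sigma$. The LNDs $m_i'\partial_{y_i}-m_i\partial_{y_i'}$ make $F^\circ$ a $\mathbf G_a^r$-torsor over $\A^n\setminus\Sigma$.

\begin{Lemma}\label{Lem lift}
Assume that $F$ is integral and dominates $\A^n$. Let $\partial$ be an LND of $\Q[\beta,\gamma]$, where $\gamma$ is a set of further variables, and let $f\in I[\gamma]$ satisfy $\partial f=0$. Then $f\partial$ lifts to an LND $\delta$ of $\OO(F)[\gamma]$.
\end{Lemma}

\begin{proof}
We may assume $f\neq0$. Fix $i$ and drop it from the notation. Write $f=\kappa m+\kappa'm'$ and put $\eta=\kappa y'-\kappa'y$, so that
\[
fy=\kappa\ell-m'\eta,\qquad fy'=\kappa'\ell+m\eta.
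\]
Then $\OO(F)[\gamma,1/f]$ is a polynomial ring over $\Q[\beta,\gamma,1/f]$ in the $\eta_i$, and we extend $\partial$ to it by $\partial\eta_i=0$. The LND $\delta=f\partial$ preserves $\OO(F)[\gamma]$, because
\begin{equation}\label{Eq lift}
\delta y=\partial(\kappa\ell)-\eta\,\partial m',\qquad\delta y'=\partial(\kappa'\ell)+\eta\,\partial m.
\end{equation}
\end{proof}

\begin{Def}
A \emph{linear presentation} of a smooth affine variety $F$ is a description by equations \eqref{Eq linear} in which both $\Sigma\subseteq\A^n$ and $F\setminus F^\circ\subseteq F$ have codimension at least $2$.
\end{Def}

In this situation, LNDs span the tangent bundle along $F^\circ$, by the argument of Gromov and Winkelmann (see \cite{FKZ}). Indeed, let $\beta_0\notin\Sigma$ be a geometric point. For general $v\in\Q^n$, the projective line through $\beta_0$ in the direction $v$ misses the closure of $\Sigma$. The projection along $v$ is then finite on $\Sigma$, so there is an $f\in I$ with $\partial_vf=0$ and $f(\beta_0)\neq0$, and Lemma~\ref{Lem lift} lifts $f\partial_v$ to $F$.

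\begin{Prop}\label{Prop homogeneous}
If $F$ is flexible and has a linear presentation, then $D=F\times\A^1$ is polynomially homogeneous.
\end{Prop}

\begin{proof}
Let $u$ be the coordinate on $\A^1$. Translations in $u$ form a family, so we may change the $u$-coordinate of a point at will.

Choose LNDs $\delta_j$ spanning the tangent bundle of $F$, and put $\Gamma_0(\alpha)=\prod_j\exp(\alpha_j\delta_j)$. For every geometric point $x$, the map $\alpha\mapsto\Gamma_0(\alpha)x$ is generically smooth. Hence the orbit maps of the family $\Gamma(\alpha,\alpha')=\Gamma_0(\alpha')\Gamma_0(\alpha)$ are smooth outside codimension $2$. Writing $\A^m$ for the parameter space of $\Gamma$, we conclude:
\begin{equation}\label{Eq codim}
\text{for every $x$, the set }\{\alpha\in\A^m\mid\Gamma(\alpha)x\notin F^\circ\}\text{ has codimension}\geq2.
\end{equation}
Fix a nonzero $v\in\Q^n$ whose point at infinity is not in the closure of $\Sigma$, and a nonzero $h\in I$ with $\partial_vh=0$.

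Let $x\in D(k[T_1,\ldots,T_d])$ with $d\geq1$. By \eqref{Eq codim}, the polynomial $h(\Gamma(\alpha)x)\in k[\alpha,T]$ is nonzero. After a linear change of the $T_j$, its leading coefficient as a polynomial in $s=T_d$ is an element $H\in k[\alpha]$. Put $R=k[T_1,\ldots,T_{d-1}]$. We claim that $x\in E(R[s])\cdot x(0)$. By Lemma~\ref{Lem patching}(b), it suffices to prove this over $R_{\mathfrak m}[s]$ for a maximal ideal $\mathfrak m$, and for this we may replace $x$ by any point in its orbit.

By \eqref{Eq codim}, for general $\alpha\in\Q^m$ the curve $\Gamma(\alpha)x\bmod\mathfrak m$ lies in $F^\circ\times\A^1$, and $H(\alpha)\neq0$. Replace $x$ by $\Gamma(\alpha)x$, and then apply the lift of $\exp(H(\alpha)^{-1}s^Lh\partial_v)$ for $L\gg0$. This preserves $F^\circ$, and now the image of $x$ in $\A^n$ has the form
\[
\xi_c(s)=s^Nv+\sum_{i<N}c_is^i\qquad(c_i\in R^n).
\]
We also make the $u$-coordinate of $x$ equal to $s$.

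Let $\gamma$ be a set of $nN$ variables. The morphism
\[
\Sigma\times\A^1\times\A^{nN}\to\A^n\times\A^{nN},\qquad(\beta,u,\gamma)\mapsto(\beta-\xi_\gamma(u),\gamma)
\]
is finite. Indeed, $I$ contains a polynomial whose top-degree form does not vanish at $v$, and this gives a monic equation for $u$. The image does not contain the point $(0,c\bmod\mathfrak m)$. So there is a polynomial $f_0$ over $\Q$ such that $f=f_0(\beta-\xi_\gamma(u),\gamma)$ lies in $I[u,\gamma]$ and $\lambda=f_0(0,c)\notin\mathfrak m$.

The LND $\partial=\partial_u+\xi_\gamma'(u)\cdot\partial_\beta$ kills $f$. Let $\delta$ be the lift of $f\partial$ given by Lemma~\ref{Lem lift}. At $\gamma=c$, the element $\exp(\lambda^{-1}s\delta)\in E(R_{\mathfrak m}[s])$ takes $x(0)$ to a point above $(\xi_c(s),s)$. This point and $x$ both lie above $\A^n\setminus\Sigma$, since $f$ takes the invertible value $\lambda$ there. They thus differ by an element of $\mathbf G_a^r(R_{\mathfrak m}[s])$, which proves the claim.

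By induction on $d$, it remains to show that $E(k)$ is transitive on $D(k)$. By \eqref{Eq codim}, every $k$-point can be moved into $F^\circ\times\A^1$. Any two points of $\A^n\setminus\Sigma$ are joined to a general third one by lines avoiding $\Sigma$. These lines lift to $D$ with prescribed endpoints, and we conclude by the case $d=1$ of the claim.
\end{proof}

\section{Varieties modelling a presentation complex}\label{Sec complex}
Let $t$ be a polynomial on an affine space, and let $C\subseteq\{t=0\}$ be a smooth subvariety of codimension $j+1$ with ideal $(t,f_1,\ldots,f_j)$. The \emph{affine modification} along $t$ with centre $C$ is obtained by adjoining the $f_i/t$ to the coordinate ring \cite{KZ}. It is the smooth variety $\{f_i=tv_i\}$, and it depends only on $t$ and $C$.

For $n\geq0$, put $p_n(x)=(x-1)\cdots(x-n)$. Let $U_n\subseteq\A^2$ be the complement of the points $P_j=(0,j)$ for $1\leq j\leq n$, and let $Z_n=\{ac+p_n(b)d=1\}\subseteq\A^4$. Then $(a,b)\colon Z_n\to U_n$ is a $\mathbf G_a$-torsor. The variety $U_n$ is covered by $\Gm\times\A^1$ and $\A^1\times(\A^1\setminus\{1,\ldots,n\})$, so it is the join of $\Gm$ and $\A^1\setminus\{1,\ldots,n\}$. By homotopy purity \cite{MV}, we get equivalences
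\begin{equation}\label{Eq wedge}
Z_n\simeq U_n\simeq V_n\wedge\Gm^{\wedge2},
\end{equation}
where $V_n$ is a wedge of $n$ circles. Propositions~\ref{Prop homogeneous} and~\ref{Prop representability} apply to $Z_n\times\A^1$, so every map $Z_m\to Z_n$ in $\mathscr H$ comes from a morphism.

Fix $m$ and $n$. Write $Z=Z_m$, $U=U_n$ and $p=p_n$, as well as $z=(a,b,c,d)$ and $e=ac+p_m(b)d$. Let $\phi\colon Z\to U$ be a morphism, and extend it to a polynomial map $\A^4\to\A^2$.

\begin{Def}
Let $F=F(\phi)\subseteq\A^{10}$ be the subscheme with coordinates $z$, $t$, $w$, $v=(v_1,v_2)$ and $y=(y_1,y_2)$ defined by
\[
e-tw=1,\qquad t+y_1x_1+y_2p(x_2)=1,\qquad\text{where }x=\phi(z)+tv.
\]
Let $N=\{e-tw=1\}\subseteq\A^6$, and let $q\colon F\to N$ be the projection.
\end{Def}

Thus $F$ is the affine modification of $\A^8$, with coordinates $(z,x,y)$, along $t=1-y_1x_1-y_2p(x_2)$ with centre $\{t=0,\ e=1,\ x=\phi(z)\}$. In particular, $F$ is a smooth variety of dimension $8$ that does not depend on the extension of $\phi$. For $n=0$ we get $F\cong N\times\A^3$.

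\begin{Lemma}\label{Lem open}
There is an isomorphism of $F\times\Gm^2$ with a principal open subset $\{G\neq0\}\subseteq\A^{10}$, under which $G$ is pulled back from $\Gm^2$.
\end{Lemma}

\begin{proof}
Scaling $(c,d,w)$ identifies $\{e-tw\neq0\}\subseteq\A^{10}$ with $N\times\A^4\times\Gm$. On $N\times\A^4$, let $\Gm$ act with weight $1$ on $(t,y)$ and weight $-1$ on $(w,v)$. This fixes $x$, so it identifies $\{t+y_1x_1+y_2p(x_2)\neq0\}$ with $F\times\Gm$. For $G$ we take the product of the two torus coordinates, multiplied by a large power of $e-tw$.
\end{proof}

Let $C\subseteq F\times\A^1$ be the subscheme defined by the ideal $J=(x_1,p(x_2))$. On $C$ we have $t=1$, so $C$ is a disjoint union of the affine spaces $C_j=\{x=P_j\}\cong\A^7$. Let $\iota\colon\A^2\to F\times\A^1$ send $x$ to the point with that $x$-coordinate at which $t=1$ and at which $z$, $y$ and the last coordinate vanish.

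\begin{Lemma}\label{Lem flexible}
The variety $F\times\A^1$ is flexible and has a linear presentation. Moreover, for each $j$ there is a family $\Gamma_j$ on $F\times\A^1$ preserving $C$, such that $\alpha\mapsto\Gamma_j(\alpha)\iota(P_j)$ is an isomorphism $\A^7\to C_j$.
\end{Lemma}

\begin{proof}
Let $o$ be a geometric point of $F$ with $t=0$. Assume that $a(o)\neq0$; otherwise $p_m(b)$ is nonzero at $o$, and we argue in the same way with $d$ in place of $c$. Replace the extension $\phi$ by $\phi+(e-1)^L\xi$, for $L\gg0$ and general $\xi\in\Q^2$. Let $h\in J\subseteq\Q[z,t,v]$ be the resultant of $x_1$ and $p(x_2)$ with respect to $c$. Then $h(o)\neq0$. Indeed, on the line through $o$ in the $c$-direction, the leading coefficient $a^L\xi_1$ of $x_1$ is nonzero, and $x$ avoids the $P_j$: where $e=1$ because $\phi(Z)\subseteq U$, and elsewhere because $\xi$ is general.

By Lemma~\ref{Lem lift}, the LND $h\partial_c$ lifts to an LND $\delta$ on the hypersurface defined by the second equation of $F$. We have $\delta e=ah$ and $\delta^2e=0$. Writing $w'$ for the coordinate on $\A^1$, we see that $\exp(w'\delta)$ identifies $F\times\A^1$ with
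\[
F'=\{tw-ahw'=e-1,\quad x_1y_1+p(x_2)y_2=1-t\}.
\]
(A free variable is traded for a linear term in the same way in \cite{OAI}.) This identification preserves $t$, $ah$ and $J$, and is the identity on $w'=0$.

The equations of $F'$ have the form \eqref{Eq linear} over the space $\A^7$ with coordinates $(z,t,v)$, with $\Sigma=V(t,ah)\cup V(J)$ of codimension $2$. The complement of $F'^\circ$ is the union of $C$ and a proper closed subset of the irreducible divisor $\{t=0\}$. So this is a linear presentation, and $o\times\A^1$ lies in $F'^\circ$. Varying $o$, we see that LNDs span the tangent bundle outside $C$.

We now work on $F'$. Over $t\neq0$ it has coordinates $(z,x,y,w')$. An LND in these coordinates that kills $t$ extends to $F'$ after multiplication by a power of $t$, and this does not change its restriction to $C$. In this way, we obtain families preserving $C$ that translate $z$ and $w'$ on it. Likewise, the LNDs
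\[
p(x_2)\partial_{x_1}-y_1\partial_{y_2},\qquad x_1\partial_{x_2}-y_2p'(x_2)\partial_{y_1}
\]
give families that act on the $y$-coordinates of $C_j$ by all elementary matrices, and fix $z$.

Let $\beta_0\in\A^7$ be the image of $\iota(P_j)$, which is a smooth point of the scheme $\Sigma$. A general projective line through $\beta_0$ meets the closure of $\Sigma$ only in the reduced point $\beta_0$. Let $\partial$ be its direction, so that $\partial t\neq0$. The projection along $\partial$ is finite on $\Sigma$, and is a closed immersion above a neighbourhood of the image of $\beta_0$. Hence there is an $f\in I\cap\ker\partial$ with $df\neq0$ at $\beta_0$.

Write $f=\kappa x_1+\kappa'p(x_2)$. Then $(\kappa,\kappa')\neq0$ and $\kappa\,\partial x_1+\kappa'\partial p(x_2)=0$ at $\beta_0$. The lift of $f\partial$ preserves $C$ and the fibre above $\beta_0$. By \eqref{Eq lift}, it acts on the $y$-coordinates of this fibre by the vector field
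\[
(-\partial t+\lambda\eta)\cdot(\kappa,\kappa'),\qquad\eta=\kappa y_2-\kappa'y_1,
\]
for some constant $\lambda$. Its flow is a nontrivial translation composed with a linear transvection. Composing and conjugating with elementary matrices, we obtain a family inducing all translations of $y$ on this fibre. Following it by the translations of $z$ and $w'$ gives $\Gamma_j$.

Finally, the locus where LNDs do not span the tangent space is closed and stable under all $\Q$-automorphisms, hence under all families. If it is not empty, then it contains some $C_j$. But the LND $y_1\partial_{x_2}-y_2p'(x_2)\partial_{x_1}$ kills $t$ and moves every point of $C_j$ with $y\neq0$ out of $C$. So $F'$ is flexible.
\end{proof}

To compute the homotopy type of $F$, we use the following form of excision.

\begin{Lemma}\label{Lem excision}
Let $f\colon X'\to X$ be a morphism of smooth varieties of the same dimension, and let $C\subseteq X$ be a closed subscheme such that $C'=f^{-1}(C)\to C$ is an isomorphism. Then $X$ is the homotopy pushout of $X\setminus C\leftarrow X'\setminus C'\to X'$.
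\end{Lemma}

\begin{proof}
The map $f$ is unramified, hence \'etale, on an open neighbourhood $X''$ of $C'$. Both $X''\to X'$ and $X''\to X$ give elementary Nisnevich squares, and these are homotopy pushouts \cite{MV}.
\end{proof}

\begin{Prop}\label{Prop type}
In $\mathscr H$, the map $q\colon F\to N$ is isomorphic to the natural map $(U/Z)\wedge\Gm\to(\A^2/Z)\wedge\Gm$.
\end{Prop}

\begin{proof}
Let $M\subseteq N\times\A^2$ be the open set of points $(z,t,w,v)$ with $x\in U$. Then $(F\times\A^1)\setminus C\to M$ is a $\mathbf G_a^2$-torsor. Choose polynomials $\chi_j$ on $\A^2$ with $\chi_j(P_j)=1$ and $\chi_j(P_i)=0$ for $i\neq j$. By Lemma~\ref{Lem flexible}, we may apply Lemma~\ref{Lem excision} to $C$ and the morphism
\[
\A^2\times\A^7\to F\times\A^1,\qquad(x,\alpha)\mapsto\prod_j\Gamma_j(\chi_j(x)\alpha)\cdot\iota(x).
\]
Restricting to $\alpha=0$, we get $F\simeq M/U$, where $U$ is embedded at $z=0$ and $t=1$.

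Finitely many $\mathbf G_a$-actions on $U$ span its tangent bundle. Since $Z$ is affine, composing them with suitable linear functions of $v$ as times gives a morphism $\theta\colon Z\times\A^2\to U$ with $\theta(z,v)\equiv\phi(z)+v$ modulo $(v_1,v_2)^2$. Put $z'=(a,b,(1+tw)c,(1+tw)d)$, and consider
\[
Z\times\A^4\to M,\qquad(z,t,w,v)\mapsto\big(z',\ t,\ w,\ (\theta(z,tv)-\phi(z'))/t\big).
\]
This is an isomorphism over $t=0$, where it only translates $v$ by a function of $(z,w)$. The open set $\{t\neq0\}\subseteq M$ is $\A^4\times U\times\Gm$. Applying Lemma~\ref{Lem excision} and restricting to $w=v=0$, we find that $M$ is the homotopy pushout of
\[
U\times\Gm\xleftarrow{\ \phi\times\id\ }Z\times\Gm\longrightarrow Z.
\]
Collapsing the fibres over $1\in\Gm$ gives $M/U\simeq(U_+\wedge\Gm)/(Z_+\wedge\Gm)\simeq(U/Z)\wedge\Gm$. These squares all map to the corresponding ones with $\A^2$ in place of $U$, where $M$ becomes $N\times\A^2$. This identifies $q$.
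\end{proof}

\section{The reduction}\label{Sec reduction}
Fix a finitely presented group $\Lambda$. The following combination of the Adian--Rabin construction with the universal central extension is the one behind Novikov's theorem.

\begin{Lemma}\label{Lem groups}
There are words $r_1,\ldots,r_m$ in letters $X_0,\ldots,X_n$, where the generators of $\Lambda$ are among $X_1,\ldots,X_n$, with the following property. For every word $\omega$ in the generators of $\Lambda$, the group
\[
\Pi_\omega=\langle X_1,\ldots,X_n\mid r_j(\omega,X_1,\ldots,X_n)\rangle
\]
satisfies $H_1(\Pi_\omega,\mathbf Z)=H_2(\Pi_\omega,\mathbf Z)=0$, and is trivial if and only if $\omega=1$ in $\Lambda$.
\end{Lemma}

\begin{proof}
By \cite[Lemma~3.6]{Mil}, there are words $\rho_j$ for which the last assertion holds. There, $X_0$ occurs only inside a commutator, and the $\rho_j$ generate the free abelian group on $X_1,\ldots,X_n$. Choose products $\rho'_i$ of the $\rho_j^{\pm1}$ that equal $X_i$ modulo commutators. The relators $\rho'_i$ and $[X_i,\rho_j]$, for $i\geq1$, present the universal central extension of the perfect group presented by the $\rho_j$.
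\end{proof}

Fix $\omega$, and write $\Pi=\Pi_\omega$. The relators define a map $r\colon V_m\to V_n$, whose cofibre $K$ is the presentation complex. Let $\pi\colon K\to S$ be the map collapsing $V_n$, where $S$ is a wedge of $m$ two-spheres.

\begin{Lemma}\label{Lem complex}
There is a pointed map $\varsigma\colon S\to K$ with $\pi\varsigma\pi\simeq\pi$. The suspension of $\pi$ has a left inverse up to pointed homotopy, and so does $\pi$ if $\Pi=1$.
\end{Lemma}

\begin{proof}
The map $\pi$ embeds $H_2(K)$ as a direct summand of $H_2(S)=\mathbf Z^m$. By Hopf's theorem, $\pi_2(K)\to H_2(K)$ is onto, since $H_2(\Pi,\mathbf Z)=0$. So some $\varsigma$ induces a retraction $H_2(S)\to H_2(K)$. As $K$ is a $2$-complex with $H_1(K)=0$, maps $K\to S$ are classified by their effect on $H_2$, and the first statement follows. The map $\varsigma\pi$ is a homology isomorphism. It is therefore a homotopy equivalence after suspension, and before suspension if $\Pi=1$.
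\end{proof}

Under \eqref{Eq wedge}, the map $r\wedge\Gm^{\wedge2}$ is represented by a morphism $\phi\colon Z_m\to U_n$, and we can compute one from $\omega$. Indeed, the homomorphism of free groups defined by $r$ is the composite of the fixed homomorphism given by $r_1,\ldots,r_m$, a sequence of substitutions $X_0\mapsto X_i^{\pm1}X_0$ spelling $\omega$, and the substitution $X_0\mapsto1$. Only finitely many homomorphisms occur here. We fix a morphism representing each of them once and for all, and compose.

Put $D=F(\phi)\times\A^2$, and write $q\colon D\to N$ for the projection. By Lemma~\ref{Lem flexible} and Proposition~\ref{Prop homogeneous}, both $D$ and $N\times\A^5$ are polynomially homogeneous. By Proposition~\ref{Prop type},
\begin{equation}\label{Eq q}
(q\colon D\to N)\ \cong\ (\pi\wedge\Gm^{\wedge3}\colon K\wedge\Gm^{\wedge3}\to S\wedge\Gm^{\wedge3})\quad\text{in }\mathscr H.
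\end{equation}
Taking real points preserves homotopy pushouts and products \cite[\S3.3]{MV}, and $\Gm(\R)\simeq S^0$. Hence $D(\R)\simeq K$ and $N(\R)\simeq S$.

\begin{Lemma}\label{Lem psi}
One can compute an endomorphism $\psi$ of $D$ that factors through $N$, and for which $q\psi$ is homotopic to $q$. If $\Pi=1$, then $\psi$ is homotopic to the identity.
\end{Lemma}

\begin{proof}
By \eqref{Eq q}, Lemma~\ref{Lem complex} and Proposition~\ref{Prop representability}, there are a morphism $\sigma\colon N\to D$ and a morphism $D\times\A^1\to N$ restricting to $q$ at $0$ and to $q\sigma q$ at $1$. We search until we find such a pair, and put $\psi=\sigma q$. If $\Pi=1$, then $q$ has a left inverse in $\mathscr H$, which gives the last statement.
\end{proof}

By Lemma~\ref{Lem open}, we may identify $\Omega=D\times\Gm^2$ with $\{G\neq0\}\subseteq\A^{12}$, where $G$ is pulled back from $\Gm^2$ and does not involve the last two variables. From now on, we use new coordinates: let $A=\A^{15}$ have coordinates $x\in\A^{12}$, $y$, $u$ and $u'$, and put
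\[
g=yG(x)+uu',\qquad\Delta=\{g=1\}\subseteq A.
\]
Then $\Delta=\Delta'\times\A^1$, where $\Delta'$ has a linear presentation with $\Delta'^\circ=\Delta'$. So $\Delta$ is polynomially homogeneous.

Identify $\Omega$ with $\{yG=1\}\subseteq\A^{13}$, and extend $\psi\times\id\colon\Omega\to\Omega\subseteq\A^{12}$ to a polynomial map $\bar\psi\colon\A^{13}\to\A^{12}$. Since $\psi\times\id$ preserves $G$, we have $1-yG(\bar\psi)=(1-yG)h$ for a polynomial $h(x,y)$. We obtain an endomorphism
\[
\Psi\colon\Delta\to\Delta,\qquad(x,y,u,u')\mapsto(\bar\psi(x,y),\,y,\,u,\,u'h).
\]

\begin{Lemma}\label{Lem Psi}
There are a family $\Gamma$ on $\Delta$ and an $\alpha\in\OO(\Delta)^l$ such that $\Psi=\Gamma(\alpha)\cdot\id$ in $\Delta(\OO(\Delta))$. If $\Pi=1$, then $\Gamma$ can be chosen to preserve $u$.
\end{Lemma}

\begin{proof}
The variety $\Delta$ is covered by $\{u\neq0\}\cong\A^{13}\times\Gm$ and $\{G\neq0\}\cong\Omega\times\A^2$. So it is the homotopy pushout of
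\[
\{u\neq0\}\longleftarrow\Omega\times\Gm\longrightarrow\Omega\times\A^1,
\]
where the last two terms are embedded at $u'=0$. The map $\Psi$ preserves this diagram, acts on $\Omega$ by $\psi\times\id$, and commutes with the equivalence $u\colon\{u\neq0\}\to\Gm$. Thus $\Psi$ is identified in $\mathscr H$ with $\mathcal J(\psi)$, where $\mathcal J(X)$ is the join of $X\times\Gm^2$ and $\Gm$. For pointed $X$ we have, naturally in $X$,
\[
\mathcal J(X)\simeq\big((S^1\wedge X\wedge(\Gm^2)_+)\vee(S^1\wedge\Gm^2)\big)\wedge\Gm.
\]
So $\mathcal J(q)$ has a left inverse, by \eqref{Eq q} and Lemma~\ref{Lem complex}. From $\mathcal J(q)\mathcal J(\psi)=\mathcal J(q)$ we conclude that $\Psi$ is homotopic to the identity. The first statement now follows from Proposition~\ref{Prop representability}.

Suppose that $\Pi=1$. By Lemma~\ref{Lem psi} and Proposition~\ref{Prop representability}, we have $\psi=\Gamma_0(\alpha_0)\cdot\id$ for a family $\Gamma_0$ on $D$. For $L\gg0$, the formula $\Gamma_1(\alpha)=\Gamma_0((yG)^L\alpha)$ defines a family on $\Omega\times\A^1$ that extends to $\A^{13}$ and preserves $y$ and $G$. It therefore acts on $\Delta$, fixing $y$, $u$ and $u'$. Lift $\alpha_0$ to polynomials in $(x,y)$. Then the $x$-components of $\Psi$ and of $\Gamma_1(\alpha_0)\cdot\id$ agree modulo $1-yG=uu'$. The two maps thus differ by a member of the family
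\[
x\mapsto x+u\alpha,\qquad u'\mapsto u'-y\,\frac{G(x+u\alpha)-G(x)}{u}\qquad(\alpha\in\A^{12}),
\]
which also preserves $u$.
\end{proof}

Write $(\xi,\zeta)$ for a point of $A\times A$. Let $Y$ be the affine modification of $A\times A$ along $t=1-g(\xi)$ with centre $\{(\Psi(\zeta),\zeta)\mid\zeta\in\Delta\}$. Explicitly, $Y$ is given by
\[
\xi-\Psi(\zeta)=tv,\qquad g(\zeta)-1=tv'\qquad(v\in\A^{15},\ v'\in\A^1).
\]

\begin{Lemma}\label{Lem Y}
We have $Y\cong\A^{30}$. If $\Pi=1$, then $u(\xi)$ is a coordinate on $Y$.
\end{Lemma}

\begin{proof}
Let $\Gamma$ and $\alpha$ be as in Lemma~\ref{Lem Psi}, and lift $\alpha$ to polynomials on $A$. Scaling $(y,u')$ identifies $\{g\neq0\}\subseteq A$ with $\Delta\times\Gm$, so $\Gamma$ acts on $\{g\neq0\}$ preserving $g$. For $L\gg0$, the map
\[
(\xi,\zeta)\mapsto\big(\Gamma(g(\xi)^L\alpha(\zeta))\cdot\xi,\ \zeta\big)
\]
and its inverse extend to $A\times A$. This automorphism preserves $t$ and takes the diagonal of $\Delta$ to the centre of $Y$. It preserves $u(\xi)$ if $\Gamma$ preserves $u$. The diagonal of $\Delta$ has ideal $(t,\zeta-\xi)$, so the modification with this centre is an affine space with coordinates $\xi$ and $(\zeta-\xi)/t$.
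\end{proof}

\begin{Thm}\label{Thm reduction}
For every finitely presented group $\Lambda$, there is an algorithm that takes a word $\omega$ in the generators of $\Lambda$ to a polynomial $f_\omega\in\Q[x_1,\ldots,x_{30}]$, such that:
\begin{enumerate}
\item if $\omega=1$ in $\Lambda$, then $f_\omega$ is a coordinate over $\Q$;
\item if $\omega\neq1$ in $\Lambda$, then the real zero locus of $f_\omega$ has a nontrivial covering space.
\end{enumerate}
\end{Thm}

\begin{proof}
The equations of $Y$ are computable from $\omega$. By Lemma~\ref{Lem Y}, a search for an isomorphism $Y\cong\A^{30}$ terminates. Let $f_\omega$ be the polynomial corresponding to $u(\xi)$. Then (a) holds by Lemmas~\ref{Lem groups} and~\ref{Lem Y}.

For (b), let $W\subseteq Y(\R)$ be the zero locus of $u(\xi)$. Write $x$ and $y$ for the corresponding coordinates of $\xi$, so that $t=1-yG(x)$ on $W$. On $W_-=W\cap\{t\leq0\}$ we have $G(x)\neq0$, so $x$ defines a map $W_-\to\Omega(\R)\to D(\R)$. Pull back the universal cover of $D(\R)\simeq K$ along this map.

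On $W\cap\{t=0\}$, we have $\zeta\in\Delta$, $\xi=\Psi(\zeta)$ and $u(\zeta)=0$. So the map to $D(\R)$ factors there through $\psi$, and hence through the simply connected space $N(\R)$. Our covering is therefore trivial on $W\cap\{t=0\}$, and we may glue it to a trivial covering of $W\cap\{t\geq0\}$. The points with $\zeta=0$, $u(\xi)=u'(\xi)=0$ and $yG(x)=2$ form a copy of $\Omega(\R)$ in $W_-$. The covering is nontrivial on this copy, because $\Pi\neq1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm main}]
Take for $\Lambda$ a group with unsolvable word problem \cite{Mil}, and view $f_\omega$ as a polynomial in $n\geq30$ variables. If $\omega=1$, then it is a coordinate over $k$. Conversely, if it is a coordinate over $k$, then it is one over a real closure of $k$, hence over $\R$ by Tarski's transfer principle. Its real zero locus is then homeomorphic to $\R^{n-1}$, so $\omega=1$ by Theorem~\ref{Thm reduction}(b).
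\end{proof}

\begin{Cor}\label{Cor degree}
For $n\geq30$, there is no computable function $B$ such that every coordinate $f\in\Q[x_1,\ldots,x_n]$ is a component of an automorphism of degree at most $B(f)$.
\end{Cor}

\begin{proof}
Here $B$ is to be defined on all polynomials. Given such a function, we would have $\omega=1$ if and only if $f_\omega$ is a component of a real automorphism of degree at most $B(f_\omega)$. The inverse has degree at most $B(f_\omega)^{n-1}$ \cite{BCW}, so this is decidable by Tarski's algorithm.
\end{proof}

\begin{Cor}\label{Cor linearisation}
No algorithm decides whether a given action of $\Gm$, or a given involution, on $\A^{30}_\Q$ is linearisable over $\Q$.
\end{Cor}

\begin{proof}
Let $\Gm$ act on both copies of $A$ with weight $1$ on $u$ and weight $-1$ on $u'$. Then $\Psi$ is equivariant, so $\Gm$ acts on $Y\cong\A^{30}$.

Suppose that $\omega=1$. In the second part of the proof of Lemma~\ref{Lem Psi}, the parameters of $\Gamma_1$ are invariant, and those of the last family are $u'$ times polynomials in $(x,y)$. The automorphism in the proof of Lemma~\ref{Lem Y} is then equivariant, and the action is linear in the coordinates found there.

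Suppose that $\omega\neq1$. The fixed loci of $\Gm$ and of $-1\in\Gm$ lie in $\{u(\xi)=0\}$, and contain the copy of $\Omega$ used in the proof of Theorem~\ref{Thm reduction}. Their real points thus have a nontrivial covering space, so neither fixed locus is an affine space.
\end{proof}

\end{document}
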